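\documentclass[preprint]{elsarticle}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\IN}{\mathbf{N}}
\newcommand{\IZ}{\mathbf{Z}}
\newcommand{\IQ}{\mathbf{Q}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\str}[1]{\mathscr{#1}}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{frontmatter}
\title{On decidable expansions of $(\IZ,+,<,0)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

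\begin{abstract}
Let $p_{\phi}(L)$ be the number of patterns that a formula $\phi$ traces on boxes of side $L$ in an expansion of Presburger arithmetic. We prove that if the expansion has a decidable theory, then $p_{\phi}(L)\le\exp(L^{o(1)})$ for every $\phi$. A formula with more patterns yields a uniform coding of all finite graphs, although multiplication may remain undefinable. As a consequence, $\Th(\IZ,+,<,0,A)$ is undecidable whenever $A$ is a set of primes, or of sums of two squares, whose reciprocals have a divergent sum. For every set of primes of positive upper relative density, we also obtain a definition of multiplication.
\end{abstract}
\end{frontmatter}

\section*{Introduction}

Much work has gone into finding predicates that can be added to Presburger arithmetic without destroying its good behaviour. A. L. Sem\"enov \cite{Sem} proved decidability for effectively sparse sequences, and F. Point \cite{P} obtained quantifier elimination for many of them. Q. Lambotte and F. Point \cite{LP} showed that a regular sequence, such as the factorials or the Fibonacci numbers, gives a superstable expansion of $(\IZ,+,0)$, and a NIP expansion of $(\IZ,+,<,0)$ when it is congruence periodic. An automatic set, which may well be dense, also gives a decidable expansion \cite{Buc}.

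The negative results usually exploit precise information on a given predicate (see the survey \cite{Bes}). The primes are the standard test case. P. T. Bateman, C. G. Jockusch and A. R. Woods \cite{BJW} defined multiplication from addition and the primes under Dickson's Conjecture, and M. Boffa \cite{Bof} did the same for the primes in a progression. Recently, J. Nieuwveld \cite{Nie} proved undecidability for the set of all primes without that conjecture, though without defining multiplication.

Our aim is a restriction that \emph{every} decidable expansion obeys. We find one by counting types. Given a formula $\phi(\bar x;\bar y)$ with $|\bar x|=d$, let $p_{\phi}(L)$ be the number of subsets of $[0,L)^{d}$ cut out by translates of instances of $\phi$. For the formula $x\in A$, this is the subword complexity of $A$. In a NIP theory, $p_{\phi}$ is bounded by a polynomial. But a decidable expansion need not be NIP, and the trivial bound is $2^{L^{d}}$.

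\begin{theoremi}[Theorem \ref{theorem-main}]\label{theorem-a}
Let $\str{Z}$ be an expansion of $(\IZ,+,<,0)$. Either $\str{Z}$ codes all finite graphs, and then $\Th(\str{Z})$ is undecidable, or for every formula $\phi$ there is $c>0$ such that
\[p_{\phi}(L)\le\exp\exp\big((\log L)^{1-c}\big)\quad\text{for all large }L.\]
\end{theoremi}

Thus a single formula with $\exp(L^{\epsilon})$ patterns, for infinitely many $L$, forces undecidability. In the language of \cite{FP}, every set definable in a decidable expansion has entropy dimension zero. Nothing is assumed about \emph{which} patterns occur. They may be very sparse, or far apart like the words of an error-correcting code. The first alternative cannot be strengthened to the definability of multiplication, even for sets with $2^{L^{1-o(1)}}$ patterns (Proposition \ref{proposition-no-mult}).

To apply Theorem \ref{theorem-a} to a set, one only has to show that no pattern occurs too often. This is what sieve methods do. Call $A\subset\IN$ \emph{sifted} if, for a positive proportion of the primes $p$, no element $a>p$ of $A$ is divisible by $p$ exactly once (see Definition \ref{definition-sifted}).

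\begin{theoremi}[Theorem \ref{theorem-sifted}]\label{theorem-b}
Let $A$ be sifted, for instance any set of primes or of sums of two squares. Assume that for some $C$ we have $|A\cap[0,N]|\ge N/(\log N)^{C}$ for infinitely many $N$. Then $\Th(\IZ,+,<,0,A)$ is undecidable.
\end{theoremi}

For the set of all primes, this is Nieuwveld's theorem. For arbitrary subsets we know of no earlier result, even a conditional one. Indeed, a set of primes of relative density $1$ can have gaps tending to infinity \cite[Remark 1.4]{TZ}, so the constellations provided by Dickson's Conjecture may be absent from it. When the relative density is positive we obtain more.

\begin{theoremi}[Theorem \ref{theorem-mult}]\label{theorem-c}
Let $A$ be any set of primes of positive upper relative density. Then multiplication is definable in $(\IZ,+,<,0,A)$.
\end{theoremi}

The paper is organized as follows. Section \ref{section-patterns} is devoted to Theorem \ref{theorem-a}. Its core is Proposition \ref{proposition-marked}, a combinatorial statement on large sets of words. It shows that four patterns suffice to define an arbitrarily long sequence of integers, with some freedom in the position of each term. We prove it with Shannon entropy. Comparing two such sequences then gives arbitrary pairs of finite linear orders, hence arbitrary finite graphs. We close the section with the limits of the theorem. In particular, we do not know whether the second alternative can be improved to a polynomial bound.

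In Section \ref{section-sifted}, we deduce Theorem \ref{theorem-b} from Theorem \ref{theorem-a} and prove Theorem \ref{theorem-c} by a separate argument. The only number theory needed is elementary sieve theory.

The closest general results that we know of are those of T. Karimov, J. Nieuwveld and J. Ouaknine \cite{KNO}, which develop the method of P. Hieronymi and C. Schulz \cite{HS}. They derive undecidability from the ability of a sequence to realize arbitrary finite sequences or permutations. Our last step, the passage through permutations, is of the same kind. The difference is that we obtain the permutations from a count alone. We also use a standard regularization of a set of words (compare \cite{ANSTV}), the larger sieve of P. X. Gallagher \cite{Gal} much as C. Elsholtz \cite{Els} applied it to sumsets in the primes, and the covering argument of I. Z. Ruzsa \cite{Ruz}.

\subsection*{Notation and convention}

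We write $[n]$ for $\{1,\ldots,n\}$, and all intervals are intervals of integers. For sets of integers, $E<E'$ means that each element of $E$ is smaller than each element of $E'$. Logarithms are natural. Both $f\ll g$ and $f=O(g)$ mean $|f|\le Cg$ for some constant $C$, and subscripts indicate what $C$ depends on.

The letter $\str{Z}$ always denotes an expansion of $(\IZ,+,<,0)$, and $\str{Z}_{A}$ is the expansion by a predicate for $A\subset\IZ$. Every integer is definable, so parameters do not affect the definability of a single set. For $A\subset\IN$, our results on $\str{Z}_{A}$ hold equally for $(\IN,+,A)$.

A \emph{word} of length $Q$ is a function on $[Q]$ with values in an arbitrary set. Its restriction to $T\subset[Q]$ is denoted $w_{T}$.

\section{Expansions of $(\IZ,+,<,0)$ with many patterns}\label{section-patterns}

\begin{definition}
Let $\phi(\bar x;\bar y)$ be a formula with $|\bar x|=d$, and let $\bar L=(L_{1},\ldots,L_{d})$ be a tuple of positive integers. A \emph{pattern of size $\bar L$} is a set of the form
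\[\{\bar x\in[0,L_{1})\times\cdots\times[0,L_{d})\mid\str{Z}\models\phi(\bar x+\bar a;\bar b)\},\]
where $\bar a\in\IZ^{d}$ and $\bar b\in\IZ^{|\bar y|}$. We let $F_{\phi}(\bar L)$ be the set of these patterns, and put $p_{\phi}(L)=|F_{\phi}(L,\ldots,L)|$. When $\phi$ is the formula $x\in A$, we write $p_{A}$.
\end{definition}

\begin{definition}
We say that $\str{Z}$ \emph{codes all finite graphs} if there are formulas $V(x;\bar z)$ and $E(x,x';\bar z)$ such that each non-empty finite graph is isomorphic, for some $\bar c$, to the set defined by $V(x;\bar c)$ equipped with the relation defined by $E(x,x';\bar c)$.
\end{definition}

Here are some examples to keep in mind:
\begin{itemize}
\item if $\Th(\str{Z})$ is NIP, as for the expansions of Presburger arithmetic in \cite{LP}, then each $p_{\phi}$ is polynomially bounded, by the Sauer--Shelah lemma;
\item B\"uchi arithmetic is decidable and not NIP. Each $p_{\phi}$ is again polynomially bounded, since the high digits of the parameters matter only through the state of an automaton;
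\item if every finite binary word occurs in the indicator function of $A$, then $p_{A}(L)=2^{L}$, and it is well known that multiplication is definable.
\end{itemize}

This section proves the following theorem.

\begin{theorem}\label{theorem-main}
Assume that $\str{Z}$ does not code all finite graphs, which is the case if $\Th(\str{Z})$ is decidable. Then for every formula $\phi$ there is $c>0$ such that $\log p_{\phi}(L)\le\exp((\log L)^{1-c})$ for all large $L$.
\end{theorem}

Let us explain the idea. The set where two patterns differ is definable. By counting, we can make two patterns agree on a long interval and then differ, but we have no control on what follows the first difference. So we use two pairs of patterns that take turns: while one pair is out of control, the other one agrees. The places where they exchange roles form a definable set. The difficulty is that forcing a pair to agree again later on may destroy an earlier difference. We avoid this by letting the successive intervals shrink so fast that all the later ones together carry less information than the current one.

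\subsection{Graphs and pairs of orders}

\begin{lemma}\label{lemma-orders}
\begin{enumerate}
\item If $\str{Z}$ codes all finite graphs, then $\Th(\str{Z})$ is undecidable.
\item Assume that there are formulas $X(x;\bar z)$ and $O(x,x';\bar z)$ with the following property. For every $K$ and every linear order $\prec$ on $[K]$, there is $\bar c$ such that $X(x;\bar c)$ defines a set $\{x_{1}<\cdots<x_{K}\}$, and $O(x_{i},x_{j};\bar c)$ holds exactly when $i\prec j$. Then $\str{Z}$ codes all finite graphs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A subset of $\IZ$ is finite exactly when it is bounded. So from a sentence $\sigma$ about graphs one can compute a sentence saying that $\sigma$ holds in each non-empty finite graph defined by $V$ and $E$. This new sentence holds in $\str{Z}$ if and only if $\sigma$ holds in all non-empty finite graphs, and the set of such $\sigma$ is not recursive \cite{Lav}.

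(2) Given a non-empty finite graph, let $\Omega$ consist of its vertices, its edges, one extra edge with no endpoint, and its flags. A flag is a pair formed by an edge and one of its endpoints. Order $\Omega$ in two ways. In the order $<$, list all edges, and then each vertex immediately followed by its flags. In the order $\prec$, list all vertices, and then each edge immediately followed by its flags.

Take as parameters the $<$-first vertex $a$ and the $\prec$-first edge $b$. The edges are the elements $z<a$, the vertices are the elements $z\prec b$, and the other elements are the flags. The vertex of a flag is the last vertex before it in $<$, and its edge is the last edge before it in $\prec$. Two distinct vertices are adjacent when they have flags with the same edge. These definitions do not depend on the graph, and by assumption $X$ and $O$ define a copy of $(\Omega,<,\prec)$.
\end{proof}

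\subsection{Marked sequences in a set of words}\label{section-marked}

\begin{definition}\label{definition-marked}
Let $F$ be a set of words of length $Q$, and let $1\le j_{1}<\cdots<j_{K}\le t\le Q$. Put $j_{K+1}=t+1$ and, for $e\in\{0,1\}$,
\[T_{e}=[t]\setminus\bigcup_{\substack{i\in[K]\\ i\equiv e\ (\mathrm{mod}\ 2)}}[j_{i},j_{i+1}).\]
The sequence $(j_{1},\ldots,j_{K})$ is \emph{marked in $F$ up to $t$} if, for each $e\in\{0,1\}$, there are two words in $F$ that agree on $T_{e}$ and differ at $j_{i}$ for every $i\in[K]$ with $i\equiv e\pmod 2$.
\end{definition}

For the rest of this subsection, fix $K\ge1$ and $0<\alpha\le1/2$. We define two strictly decreasing sequences of powers of $1/2$, starting with $r_{1}=\rho_{1}=1$. For $i\in[K]$, let $r_{i+1}$ be the largest power of $1/2$ such that
\begin{equation}\label{eq-r}
3r_{i+1}^{\alpha}\le \frac{r_{i}}{3K}.
\end{equation}
Put $m=r_{K}/(3K)$. For $k\in[K]$, let $\rho_{k+1}$ be the largest power of $1/2$ such that
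\begin{equation}\label{eq-rho}
3(2\rho_{k+1})^{\alpha}<\frac{m\rho_{k}}{2}.
\end{equation}
Finally, let $Q=1/\rho_{K+1}$ and $D_{k}=\rho_{k}Q$. Since $\rho_{2}\le r_{K+1}$, the numbers $r_{i}Q$ and $D_{k}$ are integers dividing $Q$. By (\ref{eq-rho}), we have $m\ge2/Q$. An induction gives $\log(1/r_{i})\ll_{K}\alpha^{1-i}$ and $\log(1/\rho_{k+1})\ll_{K}\alpha^{1-K-k}$, so that
\begin{equation}\label{eq-Q}
\log Q\ll_{K}\alpha^{-2K}.
\end{equation}

\begin{proposition}\label{proposition-marked}
There is a constant $C$, depending only on $K$, with the following property. Let $F$ be a finite set of words of length $Q$ with $H=\log|F|\ge Q^{C}$. Assume that for every non-empty interval $J\subset[Q]$,
\begin{equation}\label{eq-spread}
\log|\{w_{J}\mid w\in F\}|\le 2H(|J|/Q)^{\alpha}.
\end{equation}
Then there are $t\in[Q]$ and subsets $E_{1}<\cdots<E_{K}$ of $[t]$ such that:
\begin{enumerate}
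\item every sequence in $E_{1}\times\cdots\times E_{K}$ is marked in $F$ up to $t$;
\item for all $i,k\in[K]$, there are $j,j'\in E_{i}$ with $D_{k+1}<j'-j<D_{k}$.
\end{enumerate}
\end{proposition}

\subsubsection{The entropy function}

We first prove a version of the proposition for Shannon entropy, denoted $S$. Let $w$ be a random word of length $Q$ with finitely many values and $S(w)>0$. For $T,T'\subset[Q]$, put
\[h(T)=S(w_{T})/S(w)\quad\text{and}\quad h(T\mid T')=h(T\cup T')-h(T').\]
We write $j$ for $\{j\}$. We will use the chain rule, and the fact that $h(T\mid T')$ is non-negative and does not increase when $T'$ is enlarged.

\begin{lemma}\label{lemma-entropy}
Assume that $h(J)\le3(|J|/Q)^{\alpha}$ for every interval $J\subset[Q]$. Then there are $t\in[Q]$ and subsets $E_{1}<\cdots<E_{K}$ of $[t]$ that satisfy condition 2 of Proposition \ref{proposition-marked}, and such that for all $(j_{1},\ldots,j_{K})\in E_{1}\times\cdots\times E_{K}$,
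\[h(j_{i}\mid T_{e})\ge Q^{-2}\quad\text{whenever } i\equiv e\pmod 2.\]
\end{lemma}

\begin{proof}
Let $\mu(j)=h(j\mid[j-1])$. By the chain rule, $\mu$ is a probability measure on $[Q]$, and $\mu(J)\le h(J)$ for every interval $J$.

We first choose $t$. For $i\in[K]$, call $t\in[Q]$ \emph{$i$-bad} if $\mu((t-r_{i}Q,t])<r_{i}/K$. Cut $[Q]$ into $1/r_{i}$ intervals of length $r_{i}Q$. In each of them, the $i$-bad points have total mass less than $r_{i}/K$, as one sees by considering the largest one. So the set of all $i$-bad points has mass less than $1/K$. Hence we can fix $t$ that is not $i$-bad for any $i\in[K]$.

For $i\in[K+1]$, let $I_{i}=(t-r_{i}Q,t]\cap[Q]$. For $i\in[K]$, let $R_{i}=I_{i}\setminus I_{i+1}$. The choice of $t$ and (\ref{eq-r}) give
\[\mu(I_{i})\ge\frac{r_{i}}{K}\quad\text{and}\quad\mu(I_{i+1})\le h(I_{i+1})\le\frac{r_{i}}{3K},\]
so $\mu(R_{i})\ge 2r_{i}/(3K)$. For $j\in R_{i}$, put
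\[\nu(j)=h(j\mid[j-1]\cup I_{i+1})\le\mu(j).\]
Let $P_{i}=[\min R_{i}-1]$. By the chain rule, $\mu(R_{i})=h(R_{i}\mid P_{i})$ and $\nu(R_{i})=h(R_{i}\mid P_{i}\cup I_{i+1})$. Therefore
\[\nu(R_{i})\ge\mu(R_{i})-h(I_{i+1})\ge\frac{r_{i}}{3K}\ge m.\]
Let $E_{i}=\{j\in R_{i}\mid\nu(j)\ge m/(2Q)\}$. Then $E_{1}<\cdots<E_{K}$ and $\nu(E_{i})\ge m/2$.

Let $(j_{1},\ldots,j_{K})\in E_{1}\times\cdots\times E_{K}$ and $i\equiv e\pmod 2$. The set $T_{e}$ is contained in $[j_{i}-1]\cup[j_{i+1},t]$, hence in $[j_{i}-1]\cup I_{i+1}$. So
\[h(j_{i}\mid T_{e})\ge\nu(j_{i})\ge m/(2Q)\ge Q^{-2}.\]

It remains to check condition 2. Let $i,k\in[K]$, and cut $[Q]$ into $1/\rho_{k}$ intervals of length $D_{k}$. One of them, $J$, satisfies $\nu(E_{i}\cap J)\ge m\rho_{k}/2$. Let $j$ and $j'$ be the least and the greatest elements of $E_{i}\cap J$. Then $j'-j<D_{k}$, and
\[\frac{m\rho_{k}}{2}\le\mu([j,j'])\le h([j,j'])\le3\left(\frac{j'-j+1}{Q}\right)^{\alpha}.\]
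By (\ref{eq-rho}), we get $j'-j+1>2D_{k+1}$. So $j'-j\ge2D_{k+1}>D_{k+1}$.
\end{proof}

\subsubsection{From entropy to pairs of words}

Positive conditional entropy gives a difference at each $j_{i}$ separately, while we need all these differences at once. To get them, we pass to a subset of $F$ on which entropy can be read off from cardinalities.

\begin{proof}[Proof of Proposition \ref{proposition-marked}]
Let $\mathcal{T}$ be the set of unions of at most $K+2$ intervals of $[Q]$, so that $|\mathcal{T}|\le(Q+1)^{2K+4}$. Let $\eta=|\mathcal{T}|\log(H+1)$. Since $Q\ge2$, we can choose $C$, depending only on $K$, so that $H\ge Q^{C}$ implies
\begin{equation}\label{eq-eta}
\eta\le\frac{H}{3}\quad\text{and}\quad\frac{2H}{3Q^{2}}-\eta-2>\log K.
\end{equation}

For $T\in\mathcal{T}$ and $u\in F$, let $n_{T}(u)$ be the number of $v\in F$ with $v_{T}=u_{T}$. Each integer $\lfloor\log n_{T}(u)\rfloor$ lies in $[0,H]$. So there are integers $k_{T}$, and a set $F'\subset F$ with $|F'|\ge e^{H-\eta}$, such that $\lfloor\log n_{T}(u)\rfloor=k_{T}$ for all $u\in F'$ and all $T\in\mathcal{T}$.

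Let $w$ be uniformly distributed on $F'$, and let $T\in\mathcal{T}$. Each value of $w_{T}$ is the restriction of at least $e^{k_{T}}$ words of $F$, so there are at most $e^{H-k_{T}}$ values. Each value has probability at most $e^{k_{T}+1}/|F'|$. Hence
\begin{equation}\label{eq-uniform}
H-\eta-k_{T}-1\le S(w_{T})\le H-k_{T}.
\end{equation}
We have $S(w)\ge2H/3$, so (\ref{eq-spread}) gives the assumption of Lemma \ref{lemma-entropy}. Let $t$ and $E_{1},\ldots,E_{K}$ be given by that lemma. We only need to check condition 1.

Let $(j_{1},\ldots,j_{K})\in E_{1}\times\cdots\times E_{K}$, let $e\in\{0,1\}$, and fix $u\in F'$. For $i\equiv e\pmod2$, the sets $T=T_{e}$ and $T'=T_{e}\cup\{j_{i}\}$ belong to $\mathcal{T}$. By (\ref{eq-uniform}) and (\ref{eq-eta}),
\[\log\frac{n_{T}(u)}{n_{T'}(u)}\ge k_{T}-k_{T'}-1\ge S(w_{T'})-S(w_{T})-\eta-2\ge\frac{2H}{3Q^{2}}-\eta-2>\log K.\]
So among the words of $F$ that agree with $u$ on $T_{e}$, the proportion that also agree with $u$ at $j_{i}$ is less than $1/K$. Hence one of these words differs from $u$ at $j_{i}$ for every $i\equiv e\pmod2$.
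\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{theorem-main}]
Let $\phi(\bar x;\bar y)$, with $|\bar x|=d$, be a formula for which no $c$ works. We check the assumption of Lemma \ref{lemma-orders}(2). Fix $K$ and a linear order $\prec$ on $[K]$, and let $c=1/(2K+2)$. There are arbitrarily large $L$ such that
\[\log p_{\phi}(L)>\exp\big((\log L)^{1-c}\big)=L^{2d\alpha},\quad\text{where }\alpha=\frac{(\log L)^{-c}}{2d}.\]
Let $Q$, $D_{k}$ and $C$ be associated with $K$ and $\alpha$ as in Subsection \ref{section-marked}. By (\ref{eq-Q}), we have $\log Q\ll_{K,d}(\log L)^{1-2c}$. So we may take $L$ large enough that $Q^{C}\le L^{\alpha}$.

\medskip
\noindent\emph{Choice of a box.}
Choose $\bar L\in[L]^{d}$ that maximizes
\[\frac{\log|F_{\phi}(\bar L)|}{(L_{1}\cdots L_{d})^{\alpha}}.\]
Let $F=F_{\phi}(\bar L)$ and $H=\log|F|$. Comparing with $(L,\ldots,L)$, we get $H\ge L^{d\alpha}\ge Q^{C}$. Since $H\le L_{1}\cdots L_{d}$, some side of the box has length at least $L^{\alpha}\ge Q$. To simplify the notation, we assume that it is $L_{1}$. (In the formulas below, one more parameter indicates which side is used.)

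For $j\in[Q]$, let
\[B_{j}=\{x\in\IZ\mid(j-1)L_{1}/Q\le x<jL_{1}/Q\}.\]
We view a pattern in $F$ as a word of length $Q$, whose $j$-th letter is the part of the pattern with first coordinate in $B_{j}$. Let $J\subset[Q]$ be a non-empty interval. Then $\bigcup_{j\in J}B_{j}$ is an interval of length $\ell\le\min\{L_{1},2|J|L_{1}/Q\}$. The restriction of a word of $F$ to $J$ is, up to translation, a pattern of size $(\ell,L_{2},\ldots,L_{d})$. By maximality,
\[\log|F_{\phi}(\ell,L_{2},\ldots,L_{d})|\le H(\ell/L_{1})^{\alpha}\le2H(|J|/Q)^{\alpha}.\]
So Proposition \ref{proposition-marked} applies, and gives $t$ and $E_{1},\ldots,E_{K}$.

\medskip
\noindent\emph{Marked sequences are definable.}
Let $(j_{1},\ldots,j_{K})\in E_{1}\times\cdots\times E_{K}$. For $e\in\{0,1\}$, take two patterns as in Definition \ref{definition-marked}. Let $\Delta_{e}$ be the set of $x\in B_{1}\cup\cdots\cup B_{t}$ such that these two patterns differ at some point with first coordinate $x$. This set is defined by a formula that depends only on $\phi$. Its parameters are those of the two patterns, the tuple $\bar L$, and $\max B_{t}$.

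Consider the consecutive intervals $Z_{i}=\bigcup_{j_{i}\le j<j_{i+1}}B_{j}$, for $i\in[K]$. The set $\Delta_{e}$ is contained in the union of the $Z_{i}$ with $i\equiv e\pmod2$, and it meets $B_{j_{i}}$ for each such $i$. Let $X$ consist of the least element of $\Delta_{0}\cup\Delta_{1}$, together with the elements of each $\Delta_{e}$ whose predecessor in $\Delta_{0}\cup\Delta_{1}$ lies in $\Delta_{1-e}$. Then $X$ consists of the least elements of the sets $(\Delta_{0}\cup\Delta_{1})\cap Z_{i}$. So
\[X=\{x_{1}<\cdots<x_{K}\}\quad\text{with }x_{i}\in B_{j_{i}},\]
and $X$ is defined by a formula that depends only on $\phi$.

\medskip
\noindent\emph{The second order.}
Let $\pi$ be the permutation of $[K]$ such that $i\prec i'$ if and only if $\pi(i)>\pi(i')$. For each $i$, choose $j_{i},j'_{i}\in E_{i}$ with
\[D_{\pi(i)+1}<j'_{i}-j_{i}<D_{\pi(i)}.\]
Apply the previous step to the two sequences $(j_{i})$ and $(j'_{i})$. We get uniformly definable sets $X=\{x_{1},\ldots,x_{K}\}$ and $Y=\{y_{1},\ldots,y_{K}\}$, with $x_{i}\in B_{j_{i}}$ and $y_{i}\in B_{j'_{i}}$. They satisfy $x_{1}<y_{1}<x_{2}<\cdots<y_{K}$, so $y_{i}$ is the least element of $Y$ above $x_{i}$. Moreover,
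\[\big|(y_{i}-x_{i})-(j'_{i}-j_{i})L_{1}/Q\big|<L_{1}/Q.\]
If $i\prec i'$, then $j'_{i}-j_{i}<D_{\pi(i)}\le D_{\pi(i')+1}<j'_{i'}-j_{i'}$. So the integers $j'_{i}-j_{i}$ and $j'_{i'}-j_{i'}$ differ by at least $2$, and $y_{i}-x_{i}<y_{i'}-x_{i'}$.

Thus $\prec$ is defined on $X$ by comparing the distances to the next element of $Y$. None of the formulas used depends on $K$ or on $\prec$. By Lemma \ref{lemma-orders}, $\str{Z}$ codes all finite graphs.
\end{proof}

\begin{corr}\label{corollary-complexity}
Let $A\subset\IZ$ and $\epsilon>0$. If $p_{A}(L)\ge\exp(L^{\epsilon})$ for infinitely many $L$, then $\str{Z}_{A}$ codes all finite graphs, and $\Th(\str{Z}_{A})$ is undecidable.\qed
\end{corr}

We now discuss the limits of Theorem \ref{theorem-main}. First, no subexponential lower bound on $p_{A}(L)$, for infinitely many $L$, is enough to define multiplication.

\begin{proposition}\label{proposition-no-mult}
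Let $g:\IN\to\IN$ satisfy $g(L)=o(L)$. There is $A\subset\IN$ such that $p_{A}(L)\ge2^{g(L)}$ for infinitely many $L$, and multiplication is not definable in $\str{Z}_{A}$.
\end{proposition}

\begin{proof}
Let $\phi_{1},\phi_{2},\ldots$ enumerate the formulas in the variables $x,y,z$ and the language of $\str{Z}_{A}$. We construct finite sets $\emptyset=A_{0}\subset A_{1}\subset\cdots$ of positive integers, with union $A$, and integers $W_{0}=1,W_{1},\ldots$, each dividing the next.

Assume that $A_{j-1}$ is constructed. Let $W$ be a positive integer larger than its elements, let $B$ be any set of positive integers, and write $W\cdot B=\{Wb\mid b\in B\}$. Division by $W$ with remainder interprets $\str{Z}_{A_{j-1}\cup W\cdot B}$ in the disjoint union of $\str{Z}_{B}$ and of the relational structure induced on $[0,W)$ by $+$, $<$ and $A_{j-1}$. The interpreting formulas do not depend on $W$ or $B$. So the Feferman--Vaught theorem for disjoint unions \cite{FV} gives a finite set $\Psi$ of Presburger formulas such that, for all $W$ and $B$, the trace of $\phi_{j}$ on $[0,W)^{3}$ is defined by $\psi(x,y,z,W)$ for some $\psi\in\Psi$.

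Fix $\psi\in\Psi$, and consider the set of $W$ for which $\psi(x,y,z,W)$ defines $xy=z$ on $[0,W)^{3}$. This set is definable in Presburger arithmetic, using the recursion equations for multiplication. It is finite, since otherwise multiplication would be definable in Presburger arithmetic. Choose a multiple $W_{j}$ of $W_{j-1}$ outside these finite sets, and larger than the elements of $A_{j-1}$ and of all the intervals used so far.

Next, choose $K_{j}\ge j$ with $g(W_{j}K_{j})\le K_{j}$. Choose a finite set $B_{j}$ of positive integers that shows every binary word of length $K_{j}$ on some interval $[s,s+K_{j})$ with $s\ge1$. Let $A_{j}=A_{j-1}\cup W_{j}\cdot B_{j}$. The intervals used at this stage are the corresponding $[W_{j}s,W_{j}(s+K_{j}))$, and later stages do not modify them. So $p_{A}(W_{j}K_{j})\ge2^{K_{j}}$. Finally, $A=A_{j-1}\cup W_{j}\cdot B$ for some $B$, so $\phi_{j}$ does not define multiplication in $\str{Z}_{A}$.
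\end{proof}

Second, the bound of Theorem \ref{theorem-main} does not imply decidability. A non-recursive set of factorials is enumerated by a congruence periodic regular sequence, so it gives an expansion that is undecidable and, by \cite{LP}, NIP.

Finally, there is a gap between our bound and the decidable examples mentioned above. Polynomial growth of any degree occurs already in Presburger arithmetic, for the formulas $x=y_{1}\vee\cdots\vee x=y_{n}$.

\begin{question}
If $\Th(\str{Z})$ is decidable, is every $p_{\phi}$ bounded by a polynomial?
\end{question}

\section{Expansion by a sifted set}\label{section-sifted}

\begin{definition}\label{definition-sifted}
A set $A\subset\IN$ is \emph{sifted} if there are $\kappa>0$ and a set $\mathcal{P}$ of primes such that:
\begin{enumerate}
\item $\sum_{p\in\mathcal{P},\,p\le z}(\log p)/p\ge\kappa\log z$ for all large $z$;
\item if $p\in\mathcal{P}$, $a\in A$, $a>p$ and $p$ divides $a$, then $p^{2}$ divides $a$.
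\end{enumerate}
\end{definition}

The first condition holds for any set of primes of positive relative density. A subset of a sifted set is sifted. The following sets are sifted, and each has $\gg N/\log N$ elements up to $N$, since it contains a positive proportion of the primes:
\begin{itemize}
\item the primes;
\item the sums of two squares, with $\mathcal{P}$ the set of primes congruent to $3$ modulo $4$;
\item the norms of the integral ideals of a number field other than $\IQ$, by Chebotarev's theorem;
\item the $n$ such that Ramanujan's $\tau(n)$ is not divisible by a given odd prime (see \cite{Ser}).
\end{itemize}

\subsection{Undecidability}

\begin{theorem}\label{theorem-sifted}
Let $A$ be sifted. Assume that for some $C\ge1$ we have $|A\cap[0,N]|\ge N/(\log N)^{C}$ for infinitely many $N$. Then there is $\epsilon>0$ such that $p_{A}(L)\ge\exp(L^{\epsilon})$ for infinitely many $L$. Consequently, $\Th(\str{Z}_{A})$ is undecidable.
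\end{theorem}

The density assumption holds with $C=2$ as soon as the reciprocals of the positive elements of $A$ have a divergent sum.

Fix $A$, $\kappa$, $\mathcal{P}$ and $C$. For a large integer $N$, put
\[k=\lceil(\log N)^{1/2}\rceil,\qquad L=\lceil(\log N)^{C+1}\rceil,\qquad\gamma=\frac{\kappa}{4(2C+3)}.\]
Then $\log L+2\le(2C+3)\log k$. We will use the estimates $\prod_{p\le z}p\le4^{z}$ and $\sum_{p\le z}(\log p)/p=\log z+O(1)$. The latter shows that $\kappa\le1$.

\begin{lemma}\label{lemma-sieve}
If $N$ is large, then for every $X\subset[0,L)$ with $|X|=k$,
\[|\{y\in[0,N]\mid y+X\subset A\}|\le4N\exp(-\gamma k^{\kappa/3}/2).\]
\end{lemma}

\begin{proof}
Let $\omega(p)$ be the number of classes modulo $p$ that meet $X$. By the Cauchy--Schwarz inequality, at least $k^{2}/\omega(p)-k$ ordered pairs of distinct elements of $X$ are congruent modulo $p$. The product of the primes dividing the difference of such a pair is at most $L$. So, as in \cite{Gal},
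\[\sum_{p\le k}\frac{\log p}{\omega(p)}\le\log L+\frac1k\sum_{p\le k}\log p\le(2C+3)\log k.\]
Hence the primes $p\le k$ with $\omega(p)<\gamma p$ contribute at most $(\kappa/4)\log k$ to $\sum(\log p)/p$. The primes $p\le k^{\kappa/2}$ contribute at most $(\kappa/2)\log k+O(1)$.

Let $\mathcal{Q}$ be the set of $p\in\mathcal{P}$ with $k^{\kappa/2}<p\le k$ and $\omega(p)\ge\gamma p$. For large $N$ we get $\sum_{p\in\mathcal{Q}}(\log p)/p\ge1$. Each term is at most $k^{-\kappa/2}\log k$, so $|\mathcal{Q}|\ge k^{\kappa/3}$ for large $N$.

Let $y>k$ be such that $y+X\subset A$, and let $p\in\mathcal{Q}$. For $x\in X$, the integer $y+x$ is not divisible by $p$ exactly once. This excludes at least $\omega(p)(p-1)\ge\gamma p^{2}/2$ classes modulo $p^{2}$ for $y$. Moreover, $\prod_{p\in\mathcal{Q}}p^{2}\le16^{k}\le N$. By the Chinese remainder theorem, the number of $y\in[0,N]$ with $y+X\subset A$ is at most
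\[k+1+(2N+1)(1-\gamma/2)^{|\mathcal{Q}|}.\]
For large $N$, this is at most the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-sifted}]
Take $N$ large with $|A\cap[0,N]|\ge N/(\log N)^{C}$. Consider the intervals $[y,y+L)$, where $y\in[0,N]$ is a multiple of $L$. Those with fewer than $k$ elements of $A$ contain altogether at most $k(N/L+1)=o(N/(\log N)^{C})$ elements of $A$. So at least $N/(2L(\log N)^{C})$ of these intervals contain at least $k$ elements of $A$.

By Lemma \ref{lemma-sieve}, a pattern with at least $k$ elements occurs on at most $4N\exp(-\gamma k^{\kappa/3}/2)$ of these intervals. Therefore
\[p_{A}(L)\ge\frac{\exp(\gamma k^{\kappa/3}/2)}{8L(\log N)^{C}}.\]
Since $k\ge L^{1/(2C+3)}$, this exceeds $\exp(L^{\gamma})$ when $N$ is large. Corollary \ref{corollary-complexity} completes the proof.
\end{proof}

\begin{remark}
The density assumption alone is not enough. Let $A$ be the set of $n\in\IN$ whose binary digit in position $2^{j}$ is $0$ for all $j$. The number of elements of $A$ up to $N$ is of order $N/\log N$, as for the primes. But binary expansions interpret $\str{Z}_{A}$ in the weak monadic second-order theory of $\IN$ with the successor and the set of powers of $2$, and that theory is decidable \cite{ER}.
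\end{remark}

\subsection{Dense sets of primes and multiplication}

\begin{theorem}\label{theorem-mult}
Let $A$ be a set of primes and let $\delta>0$. Assume that $|A\cap[N]|\ge\delta N/\log N$ for infinitely many $N$. Then multiplication is definable in $\str{Z}_{A}$.
\end{theorem}

By Proposition \ref{proposition-no-mult}, counting patterns as above cannot give this conclusion. We use instead the classical upper bound for prime tuples. For $n\ge1$, let $\beta(n)=\prod_{p\mid n}(1-1/p)^{-1}$. Recall that $\beta(n)\ll\log\log(n+2)$ and $\sum_{n\le M}\beta(n)^{2}\ll M$.

\begin{fact}[{\cite[Theorems 2.2 and 2.3]{HR}}]\label{fact-sieve}
Let $N\ge2$, let $h_{1},\ldots,h_{k}$ be distinct integers, and put $\Delta=\prod_{i<j}|h_{i}-h_{j}|$. The number of integers $n$ such that $n+h_{1},\ldots,n+h_{k}$ are all primes in $[N]$ is $\ll_{k}\beta(\Delta)^{k-1}N/(\log N)^{k}$.
\end{fact}

Below, $N$ tends to infinity along the integers given by the assumption of the theorem. We put
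\[\lambda=\log N,\qquad M=\lfloor\lambda^{3}\rfloor,\qquad B=A\cap[N].\]
For a non-empty $U\subset[2M]$, let $n(U)$ be the number of integers $a$ with $a+U\subset B$. For each fixed $k$, Fact \ref{fact-sieve} gives, uniformly in $U$,
\begin{equation}\label{eq-upper}
n(U)\le N\lambda^{-k+o(1)}\quad\text{if }|U|=k.
\end{equation}
We first observe that a set that nearly attains this bound is definable by a fixed formula.

\begin{lemma}\label{lemma-frequent}
Fix $k\ge1$. Let $U\subset[2M]$ satisfy $|U|=k$ and $n(U)\ge N\lambda^{-k-1/10}$. If $N$ is large, then there are integers $a_{1},\ldots,a_{4}$ such that
\[U=\{h\in[2M]\mid a_{1}+h,\ldots,a_{4}+h\in B\}.\]
\end{lemma}

\begin{proof}
Choose $a_{1},\ldots,a_{4}$ independently and uniformly among the integers counted by $n(U)$. For $h\in[2M]\setminus U$, the probability that $a_{i}+h\in B$ is $n(U\cup\{h\})/n(U)$. By (\ref{eq-upper}), this is at most $\lambda^{-4/5}$ for large $N$. So the probability that the right-hand side contains an element outside $U$ is at most $2M\lambda^{-16/5}$, which tends to $0$.
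\end{proof}

Next we find two such sets whose small differences fill a positive proportion of a given progression, and nothing else.

\begin{lemma}\label{lemma-progression}
There is $c>0$, depending only on $\delta$, with the following property. Let $d,K\ge1$, and let $N$ be large in terms of $\delta$, $d$ and $K$. Then there are $U,V\subset[2M]$, both of the form given by Lemma \ref{lemma-frequent}, such that $(V-U)\cap[0,Kd)$ is a subset of $\{0,d,\ldots,(K-1)d\}$ with at least $cK$ elements.
\end{lemma}

\begin{proof}
For $a,b\in\IZ$, let $r(a,b)$ be the number of $h\in[M]$ with $a+h\in B$ and $b+h\in B$. The function $r$ vanishes outside $[-M,N]^{2}$, a set with at most $2N^{2}$ elements. We have
\[\sum_{a,b}r(a,b)=M|B|^{2}\ge\frac{\delta^{2}MN^{2}}{\lambda^{2}}.\]
By Fact \ref{fact-sieve} with $k\le2$,
\[\sum_{a,b}r(a,b)^{2}=\sum_{h,h'\in[M]}n(\{h,h'\})^{2}\ll\frac{MN^{2}}{\lambda^{2}}+\frac{MN^{2}}{\lambda^{4}}\sum_{g\le M}\beta(g)^{2}\ll\frac{M^{2}N^{2}}{\lambda^{4}}.\]
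Let $G$ be the set of pairs $(a,b)$ with $r(a,b)\ge\delta^{2}M/(4\lambda^{2})$. The pairs outside $G$ contribute at most half of the first sum. By the Cauchy--Schwarz inequality, $|G|\ge4cN^{2}$ for some $c>0$ depending only on $\delta$.

For a pair $(a,b)$, let
\[X(a,b)=\{x\in\{0,d,\ldots,(K-1)d\}\mid(a,b+x)\in G\}.\]
This set is non-empty for at most $2N^{2}$ pairs, and $\sum_{a,b}|X(a,b)|=K|G|\ge4cKN^{2}$. So at least $2cN^{2}$ pairs satisfy $|X(a,b)|\ge cK$. Hence there is a set $X$, of size $k\ge cK$, that equals $X(a,b)$ for at least $2^{1-K}cN^{2}$ pairs.

For each of these pairs, choose integers $h_{x}\in[M]$, for $x\in X$, such that
\[a+h_{x}\in B,\qquad b+x+h_{x}\in B,\qquad|h_{x}-h_{x'}|\ge2Kd\ \text{ for }x\ne x'.\]
Since $M/\lambda^{2}$ tends to infinity, this can be done in at least $(\delta^{2}M/(8\lambda^{2}))^{k}$ ways. There are at most $M^{k}$ tuples $(h_{x})_{x\in X}$. So one tuple serves for $\gg_{\delta,K}N^{2}\lambda^{-2k}$ pairs $(a,b)$. For this tuple, put
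\[U=\{h_{x}\mid x\in X\}\quad\text{and}\quad V=\{h_{x}+x\mid x\in X\}.\]
These are subsets of $[2M]$ of size $k$, and $n(U)\,n(V)\gg_{\delta,K}N^{2}\lambda^{-2k}$. By (\ref{eq-upper}), each of $n(U)$ and $n(V)$ is at least $N\lambda^{-k-o(1)}$. So Lemma \ref{lemma-frequent} applies to both sets. Finally, the separation of the $h_{x}$ gives $(V-U)\cap[0,Kd)=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem-mult}]
Let $d,K\ge1$, let $P=\{0,d,\ldots,(K-1)d\}$, and let $X=(V-U)\cap[0,Kd)$ be given by Lemma \ref{lemma-progression}. The set $X$ is defined by a formula that does not depend on $d$ or $K$. Its parameters are $N$, $M$, the integer $Kd$, and the eight integers that define $U$ and $V$.

Let $T\subset P$ be maximal such that the sets $t+X$, for $t\in T$, are pairwise disjoint. These sets consist of multiples of $d$ in $[0,2Kd)$, so $|T|\le2/c$. By maximality, $P\subset T+X-X$. As $T+X-X$ consists of multiples of $d$, we get
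\[P=(T+X-X)\cap[0,Kd).\]
Taking the elements of $T$ as further parameters, we obtain one definable family $\mathcal{S}$ of subsets of $\IZ$ that contains all the progressions $\{0,d,\ldots,(K-1)d\}$.

Now let $d\ge1$ and $z\ge0$. Then $d$ divides $z$ if and only if there is $S\in\mathcal{S}$ such that $z\in S\subset[0,z]$, and $s-d\in S$ for every positive $s\in S$. So divisibility is definable. It is classical that multiplication is then definable (see \cite{Rob}). Indeed, for $x\ge1$, the integer $x^{2}+x$ is the least positive common multiple of $x$ and $x+1$, and $2xy=(x+y)^{2}-x^{2}-y^{2}$.
\end{proof}

\end{document}
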